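\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}\def\PP{{\mathbb P}}
\newcommand\Diff{\operatorname{Diff}}\newcommand\Mod{\operatorname{Mod}}
\newcommand\MW{\operatorname{MW}}\newcommand\SL{\operatorname{SL}}
\newcommand\SO{\operatorname{SO}}\newcommand\Orth{\operatorname{O}}
\newcommand\Gr{\operatorname{Gr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{question}[theorem]{Question}

\title[Beyond the Mordell-Weil group]{Nielsen realization on the K3 manifold\\ beyond the Mordell-Weil group}
\author{Claude}
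\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Farb and Looijenga used the smooth Mordell-Weil group to realize one unipotent radical in the isometry group of the K3 lattice by diffeomorphisms. We determine which of the other unipotent radicals are virtually induced by nilpotent groups of diffeomorphisms. We then solve the bundle version of the realization problem for all solvable groups. Up to finite index, such a group is the monodromy of a smooth K3 bundle over its classifying space if and only if it is the monodromy of a Ricci-flat one, and this is decided by an explicit condition on roots.

We also show that irreducible lattices of higher rank, among them the Hilbert modular groups of real quadratic fields, act on the K3 manifold by homeomorphisms, faithfully on cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Nielsen realization problem for infinite groups on the K3 manifold. Its starting point is the theorem of Farb and Looijenga \cite{FL} that the smooth Mordell-Weil group of an elliptic surface acts by diffeomorphisms. We ask how far this extends: to other unipotent radicals, to solvable groups, and to lattices of higher rank. We begin by fixing what is meant by realizing a group.

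\subsection{Realization problems}
Let $M$ be the K3 manifold and let $\Lambda=H^2(M;\ZZ)\cong H_2(M;\ZZ)$, an even unimodular lattice of signature $(3,19)$. A \emph{root} is a vector of $\Lambda$ of square $-2$. The image of $\Diff(M)$ in $\Orth(\Lambda)$ is the subgroup $\Gamma$ of index two that preserves the orientation of the positive $3$-planes.

Call a subgroup $H\subset\Gamma$ \emph{bundle realizable} if there is a smooth $M$-bundle over the classifying space $BH$ whose monodromy on $\Lambda$ is the inclusion of $H$. Call it \emph{Ricci-flat realizable} if the fibers of some such bundle carry a continuous family of Ricci-flat metrics. A group that lifts to $\Diff(M)$ is bundle realizable, by the Borel construction. No lift of $H$ to $\Mod(M)=\pi_0\Diff(M)$ is prescribed, so our negative results apply to all lifts at once. The word \emph{virtually} refers to a subgroup of finite index.

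For finite groups, realization by isometries of a Ricci-flat metric was settled in \cite{FL1}. At the other extreme, $\Gamma$ lifts to $\Mod(M)$ \cite{BK2}, but no finite index subgroup of $\Mod(M)$ lifts to $\Diff(M)$ \cite{GKT}. Realization by bundles is also called homotopy coherent realization; see \cite{LS}.

\subsection{Unipotent radicals}
Let $0=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_l$ be a flag of isotropic subspaces of $\Lambda_\QQ$, with $l\ge1$. Its \emph{unipotent radical} is the group of elements of $\Gamma$ that preserve the flag and act trivially on each $I_j/I_{j-1}$ and on $I_l^\perp/I_l$. There are seven types of flags, according to which of the dimensions $1,2,3$ occur.

If $e$ is the fiber class of a generic elliptic fibration $\pi:M\to\PP^1$, then the radical of the line $\QQ e$ consists of the Eichler transformations $E(e\wedge c)$ with $c\in e^\perp/\ZZ e$. By \cite{FL} it is the faithful image of the smooth Mordell-Weil group $\MW(\pi)$, and it lifts to a group of fiberwise translations. Our first theorem treats all seven types.

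\begin{theorem}[{\bf Unipotent radicals}]\label{thm:rad}
For the unipotent radical $N$ of an isotropic flag, the following are equivalent:
\begin{enumerate}
\item a finite index subgroup of $N$ is the image of a finitely generated nilpotent subgroup of $\Diff(M)$;
\item $N$ is bundle realizable;
\item the flag has no member of dimension $3$.
\end{enumerate}
When these hold, the group in (1) can be chosen to preserve a generic elliptic fibration.
\end{theorem}

\subsection{Solvable groups}
By the Tits alternative, the subgroups of $\Gamma$ without nonabelian free subgroups are the virtually solvable ones. They are virtually polycyclic, and we write $h$ for Hirsch length.

Let $H\subset\Gamma$ be virtually solvable. After passing to a finite index subgroup, assume that its Zariski closure is connected. Choose a maximal $H$-invariant isotropic subspace $I\subset\Lambda_\QQ$, possibly zero, and put $k=\dim I$. We will see that $H$ acts on $I^\perp/I$ through an abelian group of semisimple elements, of rank $r\le3-k$. If $r=3-k$, then the eigenvectors whose characters are not unitary span $r$ mutually orthogonal invariant real hyperbolic planes $\Pi_1,\dots,\Pi_r$.

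\begin{definition}
A root $\delta\in I^\perp$ is \emph{obstructing} if $r=3-k$, its stabilizer satisfies $h(H_\delta)=h(H)-3$, and its projection to each $\Pi_i$ has negative square.
\end{definition}

\begin{theorem}[{\bf Realization of solvable groups}]\label{thm:solv}
For a virtually solvable subgroup $H\subset\Gamma$, the following are equivalent:
\begin{enumerate}
\item $H$ is virtually bundle realizable;
\item $H$ is virtually Ricci-flat realizable;
\item there is no obstructing root.
\end{enumerate}
\end{theorem}

A unipotent group preserves an isotropic subspace of dimension $3$, and here no passage to finite index is needed.

\begin{corollary}[{\bf Realization of unipotent groups}]\label{cor:uni}
Let $N\subset\Gamma$ be unipotent, let $\mathfrak n$ be the real Lie algebra of its Zariski closure, and let $I\subset\Lambda_\QQ$ be an invariant isotropic subspace of dimension $3$.
\begin{enumerate}
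\item If $\mathfrak n\delta=I_\RR$ for some root $\delta\in I^\perp$, then $N$ is not virtually bundle realizable.
\item Otherwise $N$ is Ricci-flat realizable.
\end{enumerate}
The largest Hirsch length of a bundle realizable unipotent subgroup is $38$, while maximal unipotent subgroups have Hirsch length $54$.
\end{corollary}

\begin{remarks}
(1) The proof that an obstructing root obstructs works for every smooth structure on $M$. So a solvable group that is bundle realizable on an exotic K3 manifold is virtually Ricci-flat realizable on the standard one.

(2) The analytic input is known. It consists of the families wall-crossing formula \cite{LL,BK1} and compactness, applied to the spin$^c$ structures with $c_1=2\delta$. Baraglia \cite{B2} used the same input to study $\pi_1\Diff(M)$. The content of Theorem \ref{thm:solv} is that for solvable groups the resulting obstruction can be computed and is the only one. Other gauge-theoretic obstructions to commuting diffeomorphisms appear in \cite{Na,B1,KKN}; they use a spin$^c$ structure fixed by the group.
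\end{remarks}

\subsection{Lattices of higher rank}
Let $\mathcal O$ be the ring of integers of a real quadratic field and let $F$ be the $2$-torus $(\mathcal O\otimes\RR)/\mathcal O$. The two groups of elementary matrices in $\SL_2(\mathcal O)$ act on $F\times F$ by fiberwise translations for the two projections. They generate $\SL_2(\mathcal O)$ \cite{Va}, an irreducible lattice in $\SL_2(\RR)\times\SL_2(\RR)$. This lattice acts on the Kummer orbifold $(F\times F)/\pm1$, but it preserves no complex structure, so the usual resolution is not equivariant. We construct an equivariant one.

\begin{theorem}[{\bf Lattices of higher rank}]\label{thm:lat}
Let $L$ be either $\SL_2(\mathcal O)/\pm1$, or $\SO^0(q,\ZZ)/\pm1$ for an integral quadratic form $q$ of signature $(2,2)$. Then $L$ acts on $M$ by homeomorphisms, and the induced action on $\Lambda$ is faithful.

For every even $d\ge2$, a finite index subgroup of $L$ acts in the same way on the simply connected elliptic surface $M_d$ of arithmetic genus $d$ without multiple fibers.
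\end{theorem}

Here $\SO^0(q,\ZZ)$ denotes the integral points of the identity component of $\SO(q,\RR)$. The form $x^2+y^2-3z^2-21w^2$ gives a lattice that is irreducible and cocompact.

In complex dimension at least $3$, Kummer constructions give holomorphic actions of higher rank lattices; see \cite{CZ}. Individual toral automorphisms were transferred to $M$ in \cite{GOR}. We know of no earlier action of an irreducible higher rank lattice on a simply connected closed $4$-manifold with infinite image on cohomology.

\subsection{What is not proved}
Theorem \ref{thm:solv} produces bundles, not actions. The nilpotent groups in Theorem \ref{thm:rad} need not act faithfully on $\Lambda$, and the actions in Theorem \ref{thm:lat} are only claimed to be continuous. We do not settle the questions in \cite{FL} about the kernels of $\Mod(\pi_d)\to\Mod(M_d)$ and $\Mod(M_d)\to\Orth(H_2(M_d))$.

\subsection{Outline}
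Section \ref{sec:back} collects what we need about Ricci-flat metrics, wall crossing and solvable groups. Theorem \ref{thm:solv} and Corollary \ref{cor:uni} are proved in \S\ref{sec:solv}. In \S\ref{sec:nil} we enlarge the Mordell-Weil group to a nilpotent group and prove Theorem \ref{thm:rad}. Theorem \ref{thm:lat} is proved in \S\ref{sec:lat}, which is independent of the rest.

\section{Background material}\label{sec:back}

\subsection{Ricci-flat families}
Let $\Gr$ be the symmetric space of positive $3$-planes in $\Lambda_\RR$. Let $\Gr^\circ\subset\Gr$ be the set of planes that are orthogonal to no root. By the Torelli theorem, the group of diffeomorphisms acting trivially on $\Lambda$ acts freely and properly on the space of unit volume Ricci-flat metrics on $M$, with quotient $\Gr^\circ$. Hence the homotopy quotient of $\Gr^\circ$ by $\Gamma$ carries a Ricci-flat $M$-bundle with the tautological monodromy; see \cite[\S4]{Gi} and \cite[\S2]{BK2}. Pulling this bundle back gives the following.

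\begin{lemma}\label{lem:rf}
If $H\subset\Gamma$ acts freely and properly on a contractible manifold $S$ and there is an $H$-equivariant continuous map $S\to\Gr^\circ$, then $H$ is Ricci-flat realizable.
\end{lemma}

\subsection{Wall crossing}
Let $E\to B$ be a smooth $M$-bundle over a closed manifold, equipped with a fiberwise metric. Over the universal cover $\tilde B$ the cohomology of every fiber is identified with $\Lambda$. The self-dual harmonic forms then define an equivariant map $p:\tilde B\to\Gr$ and a rank $3$ vector bundle $H^+$ on $\tilde B$. Orthogonal projection turns a root $\delta$ into a section $\delta^+$ of $H^+$.

\begin{lemma}\label{lem:sw}
There is a constant $R>0$ with the following property. If $\delta$ is a root and $u:D^3\to\tilde B$ is a smooth map with $|\delta^+|>R$ along $\partial D^3$, then $\delta^+|_{\partial D^3}$ has degree zero in a trivialization of $u^*H^+$.
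\end{lemma}

\begin{proof}
For a solution of the unperturbed Seiberg-Witten equations, the Weitzenb\"ock formula bounds $|F_A^+|$ in terms of the scalar curvature, independently of the spin$^c$ structure. Since $B$ is compact, there is an $R$ such that a fiber with a solution for $c_1=2\delta$ satisfies $|\delta^+|\le R$.

Give the family over $D^3$ the spin$^c$ structure with $c_1=2\delta$. Its Dirac index is $(-8+16)/8=1$, so the moduli space of one fiber has expected dimension $-2$. A family $\eta$ of perturbations has no reducible solutions exactly when the section $\phi_\eta=[\eta]-4\pi\delta^+$ of $u^*H^+$ is nowhere zero, where $[\eta]$ is the harmonic part. A generic such family over $\partial D^3$ has a signed count $SW(\eta)$ of solutions. For Dirac index $1$, the wall-crossing formula \cite{LL,BK1} says that the difference of two such counts is the primary difference of the two sections:
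\[
SW(\eta)-SW(\eta')=\pm(\deg\phi_\eta-\deg\phi_{\eta'}).
\]
For $\eta=0$ there are no solutions over $\partial D^3$, so $SW(0)=0$. Now take a generic $\eta'$ over $D^3$ with $\phi_{\eta'}$ nowhere zero. Its moduli space is a compact oriented $1$-manifold, so $SW(\eta')=0$; and $\deg\phi_{\eta'}=0$. Hence $\deg\phi_0=0$.
\end{proof}

\subsection{Solvable subgroups of $\Gamma$}\label{ss:struct}
Let $H$, $I$ and $k$ be as in the introduction. The Zariski closure $\mathbf H$ of $H$ is connected and solvable. It does not change when we pass to a finite index subgroup, and neither does the set of obstructing roots. We make such passages freely. We use standard facts on lattices in solvable groups from \cite{Ra}.

Put $V=I^\perp/I$, which has signature $(3-k,19-k)$, and write $x\mapsto\bar x$ for the projection $I^\perp\to V$. Let $A$ be the image of $H$ in $\Orth(V)$, and let $H_0$ be the kernel.

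By maximality of $I$, every $A$-invariant subspace of $V$ is nondegenerate. This applies to the fixed space of the unipotent radical of $\mathbf H$. The orthogonal complement of that fixed space has no nonzero fixed vector, so it is zero. Hence $\mathbf H$ acts on $V$ through a torus, and we may assume that $A$ is free abelian, of rank $r$.

Decompose $V=V_1\perp\dots\perp V_m$ into irreducible rational representations. The image $A_j$ of $A$ in $\Orth(V_j)$ is a discrete subgroup of a torus, so its rank is at most the positive index of $V_j$. Therefore $r\le3-k$.

Suppose that $r=3-k$. Then $A$ has finite index in $\prod A_j$, and we may assume that $A=\prod A_j$. The split part of the real Zariski closure of $A$ is a maximal split torus of $\Orth(V_\RR)$. Its nonzero weight spaces are $2r$ isotropic lines, which pair off to span the planes $\Pi_i$. Each $\Pi_i$ lies in some $V_{j,\RR}$ with $A_j$ infinite. The subspaces $\ell_1\oplus\dots\oplus\ell_r$, with $\ell_i\subset\Pi_i$ a positive line, form a flat $\mathcal F\cong\RR^r$ in the symmetric space of $V_\RR$. The group $A$ acts on $\mathcal F$ as a lattice of translations.

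The next lemma is a version of the syndetic hull of Fried and Goldman \cite{FG}.

\begin{lemma}\label{lem:hull}
After passing to a finite index subgroup, $H$ is a cocompact lattice in a contractible solvable Lie group $S$ with the following properties.
\begin{enumerate}
\item The inclusion of $H$ extends to a homomorphism $S\to\mathbf H(\RR)$.
\item $H_0$ is a cocompact lattice in a closed connected normal subgroup $S_0$ that acts trivially on $V_\RR$, and $S/S_0=A\otimes\RR$.
\item If $r=3-k$, then $A_j\otimes\RR$ acts trivially on $V_{l,\RR}$ for $l\ne j$.
\end{enumerate}
If $H$ is unipotent, one can take $S=S_0=\mathbf H(\RR)$ without changing $H$.
\end{lemma}

\begin{proof}
Write $\mathbf H=\mathbf U\rtimes\mathbf T$ over $\QQ$, with $\mathbf U$ unipotent and $\mathbf T$ a torus. Let $J$ be the image of $H$ in $\mathbf T$, which we may assume is free abelian. Choose a basis of $J$ consisting of a basis of $\ker(J\to A)$ and lifts of a basis of $A$. When $r=3-k$, take the latter to be a union of bases of the $A_j$.

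After replacing these elements by powers, each basis element $b$ has a logarithm in the real Lie algebra of the Zariski closure of $\langle b\rangle$. This logarithm vanishes on every subquotient on which $b$ acts trivially. The logarithms define a homomorphism $J\otimes\RR\to\mathbf T(\RR)$, and $H$ is a discrete subgroup of
\[
S'=\mathbf U(\RR)\rtimes(J\otimes\RR).
\]
The group $[H,H]$ is discrete and Zariski dense in the unipotent group $U'=[\mathbf H,\mathbf H](\RR)$, so it is cocompact there. Hence $H$ has discrete image in the vector group $S'/U'$. Let $S$ and $S_0$ be the preimages of the real spans of the images of $H$ and $H_0$. Properties (1)--(3) hold by construction. The last statement is Mal'cev's theorem.
\end{proof}

Fix a compact set $C\subset S$ with $S=CH$.

\begin{lemma}\label{lem:closed}
For $x\in\Lambda$, the orbits $Sx$ and $S_0x$ are closed submanifolds of $\Lambda_\RR$. Moreover $h(H)-h(H_x)\le\dim Sx$, with equality if $Sx$ is simply connected.
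\end{lemma}

\begin{proof}
The set $Hx\subset\Lambda$ is closed, so $Sx=C\cdot Hx$ is closed. The same argument applies to $S_0$. The preimage $HS_x$ of $Hx$ in $S$ is closed, so $H_x$ is cocompact in $S_x$. It follows that $H$ meets the identity component of $S_x$ in a cocompact lattice, whose Hirsch length is $\dim S_x$. Thus $h(H_x)\ge\dim S_x$, with equality if $S_x$ is connected. Finally $h(H)=\dim S$, and $S_x$ is connected if $Sx$ is simply connected.
\end{proof}

\section{Realizing solvable groups}\label{sec:solv}

Both directions of Theorem \ref{thm:solv} depend on how the orbits $S\delta$ meet maximal negative definite subspaces.

\subsection{Orbits of roots}

\begin{lemma}\label{lem:orbit}
Let $\delta\in I^\perp$ be a root. Then $\dim S\delta\le3$, with equality if and only if $h(H_\delta)=h(H)-3$. In the case of equality:
\begin{enumerate}
\item $r=3-k$, and $\bar\delta$ has nonzero projection to every $\Pi_i$;
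\item $S\delta$ is the full preimage in $I^\perp_\RR$ of $(A\otimes\RR)\bar\delta$, and is diffeomorphic to $\RR^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $S_0\delta\subset\delta+I_\RR$, we have
\[
\dim S\delta\le\dim S_0\delta+r\le k+r\le3.
\]
Suppose that $\dim S\delta=3$. Then $r=3-k$ and $S_0\delta$ is open in $\delta+I_\RR$. It is also closed, so it equals $\delta+I_\RR$. Hence $S\delta$ is the preimage of $(A\otimes\RR)\bar\delta$, and the latter orbit has dimension $r$.

Let $\Pi_i\subset V_{j,\RR}$. The rational vectors of $V_j$ orthogonal to $\Pi_i$ form a proper invariant subspace, which must be zero. So if $\bar\delta\perp\Pi_i$, then $\bar\delta$ has no component in $V_j$ and is fixed by $A_j\otimes\RR$. This contradicts the dimension of its orbit, and proves (1).

By (1), the group $A\otimes\RR$ acts freely on the orbit of $\bar\delta$, which completes the proof of (2). The statement on Hirsch lengths now follows from Lemma \ref{lem:closed}.
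\end{proof}

\subsection{The obstruction}
In the next proposition the representation need not be faithful.

\begin{proposition}\label{prop:obs}
Let $H$ be a cocompact lattice in a contractible Lie group $S$, and let $S\to\Orth(\Lambda_\RR)$ be a representation that maps $H$ into $\Gamma$. Suppose that the orbit $Z=S\delta$ of some root is a closed submanifold diffeomorphic to $\RR^3$. Suppose also that, for some $P\in\Gr$, it meets $P^\perp$ transversely in exactly one point. Then no smooth $M$-bundle over $H\backslash S$ has monodromy $H\to\Gamma$.
\end{proposition}

\begin{proof}
Suppose that there is such a bundle, and let $p:S\to\Gr$ and $R$ be as in Lemma \ref{lem:sw}. The map $p'(s)=s^{-1}p(s)$ is $H$-invariant. So its image lies in a closed metric ball $\mathcal B\subset\Gr$ centered at $P$.

Choose a smooth section $j:Z\to S$ of the orbit map, and put $u(z)=j(z)^{-1}$. The isometry $j(z)$ carries the pair $(p(u(z)),\delta)$ to the pair $(p'(u(z)),z)$. Along $u$, the section $\delta^+$ is thereby identified with the projection of $z$ to $p'(u(z))$.

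For $P'\in\Gr$, let $z^+$ be the projection of $z$ to $P'$. Since $z\cdot z=-2$, the Euclidean norm defined by $P'$ satisfies $\|z\|^2=2|z^+|^2+2$. These norms are uniformly equivalent for $P'\in\mathcal B$, and $Z$ is closed. So there is a ball $D^3\subset Z$ such that $|z^+|>R$ for all $P'\in\mathcal B$ and all $z\in Z$ outside the interior of $D^3$.

Contract $p'\circ u$ to $P$ inside $\mathcal B$. This shows that the degree of $\delta^+$ on $\partial D^3$ is the intersection number of $Z$ with $P^\perp$, which is $\pm1$. That contradicts Lemma \ref{lem:sw}.
\end{proof}

\subsection{Constructing Ricci-flat families}
The following lemma shows that the roots outside $I^\perp$ can be avoided by moving into the cusp defined by $I$.

\begin{lemma}\label{lem:cusp}
Let $Q\subset I^\perp_\RR$ be a negative definite subspace of dimension $19-k$ that is disjoint from $S\delta$ for every root $\delta\in I^\perp$. Then $H$ is Ricci-flat realizable.
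\end{lemma}

\begin{proof}
Choose a complement $W\supset Q$ of $I_\RR$ in $I_\RR^\perp$, and a basis $e_1,\dots,e_k$ of $I\cap\Lambda$. Choose $f_1,\dots,f_k\in W^\perp$ with $e_i\cdot f_j$ equal to $1$ for $i=j$ and $0$ otherwise, and with $f_i\cdot f_j=0$. For $t>0$ the subspace
\[
Q_t=Q\oplus\operatorname{span}\{te_i-t^{-1}f_i: 1\le i\le k\}
\]
is negative definite of dimension $19$, and $Q_t\cap I_\RR^\perp=Q$.

Suppose that $z\in Q_t$ lies in the $S$-orbit of a root. Then $z=c\delta$ for some $c\in C$ and some root $\delta$. Since $z\cdot z=-2$, the coefficient of $te_i-t^{-1}f_i$ in $z$ has absolute value at most $1$. Thus $|z\cdot e_i|\le1/t$. Now $\delta\cdot e_j=z\cdot ce_j$, and $ce_j$ lies in a fixed bounded subset of $I_\RR$. For $t$ larger than a constant independent of $z$, the integers $\delta\cdot e_j$ therefore vanish. Then $\delta\in I^\perp$ and $z\in Q$, contrary to the hypothesis.

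For large $t$, the formula $s\mapsto sQ_t^\perp$ thus defines an $H$-equivariant map $S\to\Gr^\circ$. Apply Lemma \ref{lem:rf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solv}]
The implication $(2)\Rightarrow(1)$ is trivial.
\smallskip

\emph{Step 1: $(1)\Rightarrow(3)$.}
Bundle realizability passes to subgroups, so we may assume that $H$ is bundle realizable and is as in Lemma \ref{lem:hull}. Suppose that $\delta$ is an obstructing root. Its orbit is described by Lemma \ref{lem:orbit}.

The projection of $\bar\delta$ to $\Pi_i$ is negative, so it is orthogonal to a unique positive line $\ell_i\subset\Pi_i$. Put $\bar P=\bigoplus\ell_i$. The group $A\otimes\RR$ acts on $\bigoplus\Pi_i$ as the group of independent hyperbolic rotations of the planes. In suitable coordinates, the projection of the orbit of $\bar\delta$ to $\bar P$ is therefore
\[
(t_1,\dots,t_r)\longmapsto(\sinh t_1,\dots,\sinh t_r).
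\]
Identify $V_\RR$ with a complement $W$ of $I_\RR$ in $I^\perp_\RR$. Put $P=\bar P\oplus P_1$, where $P_1\subset W^\perp$ is positive definite of dimension $k$. The projection $I_\RR\to P_1$ is an isomorphism, so the projection $S\delta\to P$ is a diffeomorphism. This contradicts Proposition \ref{prop:obs}.
\smallskip

\emph{Step 2: $(3)\Rightarrow(2)$.}
The negative definite subspaces $Q\subset I_\RR^\perp$ of dimension $19-k$ form a nonempty open subset of the Grassmannian of subspaces of codimension $3$. The orbits $S\delta$ of the roots in $I^\perp$ are countably many submanifolds of $I_\RR^\perp\smallsetminus\{0\}$. By Sard's theorem, almost every $Q$ is disjoint from all those of dimension less than $3$. If $r<3-k$ there are no others, and Lemma \ref{lem:cusp} finishes the proof.

Let $r=3-k$. A root $\delta\in I^\perp$ defines a wall in the symmetric space of $V_\RR$, consisting of the positive $r$-planes orthogonal to $\bar\delta$. These walls are closed and form a locally finite $A$-invariant family. Since $A$ is cocompact on $\mathcal F$, there is an $\varepsilon>0$ such that every wall within distance $\varepsilon$ of $\mathcal F$ meets $\mathcal F$. Choose the generic $Q$ so that the orthogonal complement $\bar Q^\perp\subset V_\RR$ is within distance $\varepsilon$ of $\mathcal F$.

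Suppose that $s\delta\in Q$ for some $s\in S$ and some root $\delta\in I^\perp$. Then $\dim S\delta=3$. The wall of $\delta$ contains $s^{-1}\bar Q^\perp$, and $S$ preserves $\mathcal F$. So this wall meets $\mathcal F$. The projection of $\bar\delta$ to each $\Pi_i$ is thus orthogonal to a positive line, and it is nonzero by Lemma \ref{lem:orbit}. Hence it is negative, and $\delta$ is obstructing. This contradicts (3), so Lemma \ref{lem:cusp} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uni}]
Here $k=3$ and $r=0$, and $S$ is the real Zariski closure of $N$. A root $\delta\in I^\perp$ is obstructing exactly when $\mathfrak n\delta=I_\RR$. Lemma \ref{lem:hull} requires no passage to finite index, so (1) and (2) follow from the preceding proof.

The algebra $\mathfrak n$ lies in the Lie algebra $\mathfrak b$ of the radical of a full flag ending in $I$, and $\dim\mathfrak b=20+18+16=54$. The lattice in $I^\perp/I$ is even, unimodular and definite of rank $16$, so its root system is $E_8^2$ or $D_{16}$. Choose roots $\delta_1,\dots,\delta_{16}\in I^\perp$ that are independent modulo $I$. The map
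\[
\mathfrak b\to I_\RR^{16},\qquad X\mapsto(X\delta_1,\dots,X\delta_{16}),
\]
is onto, as one sees from the transformations $E(x\wedge c)$ with $x\in I$ and $c\in I^\perp$. If $N$ is bundle realizable, then $\mathfrak n$ maps into a product of $16$ proper subspaces, so $\dim\mathfrak n\le38$.

The radical of a flag $I_1\subset I_2\subset I$ with $\dim I_j=j$, where the member $I$ is omitted, has Hirsch length $20+18=38$. It satisfies $\mathfrak n\delta\subset I_{2,\RR}$ for all $\delta\in I^\perp$, so it is realizable.
\end{proof}

\begin{example}
Obstructing roots also occur for groups of semisimple elements. Write a root as $\delta=x_1+x_2+x_3$, with the $x_i$ rational, negative and mutually orthogonal. In their orthogonal complement choose mutually orthogonal positive rational vectors $y_i$ such that $-(x_i\cdot x_i)(y_i\cdot y_i)$ is not a square. Pell's equation gives a hyperbolic isometry of the plane $\langle x_i,y_i\rangle$, a power of which extends by the identity to an element of $\Gamma$. These three elements generate a group $\ZZ^3$ with $k=0$ and $r=3$, and $\delta$ is obstructing.
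\end{example}

\section{A nilpotent extension of the Mordell-Weil group}\label{sec:nil}

Let $\pi:M\to\PP^1$ be a generic elliptic fibration with fiber class $e$. Over the regular values, the zero section identifies $M$ with the flat bundle of tori $H_1(M_b;\RR/\ZZ)$. We identify each fiberwise translation with the corresponding section. Recall from \cite{FL} that the group $\MW(\pi)$ of homotopy classes of translations is isomorphic to $e^\perp/\ZZ e$, with the class $c$ acting on $\Lambda$ as $E(e\wedge c)$.

\subsection{Twisting the base}
There is a rational elliptic surface with singular fibers $\mathrm I_9,\mathrm I_1,\mathrm I_1,\mathrm I_1$ \cite{MP}. So $wa^9=1$ in $\SL_2(\ZZ)$, where $a$ is the Dehn twist about a curve $\alpha$ and $w$ is a product of three positive Dehn twists. The three vanishing cycles of $w$ span the rational homology of the torus, since otherwise $w$ would be a positive power of one twist. By Moishezon's theorem \cite{Mo}, all factorizations of the identity into $24$ positive twists are Hurwitz equivalent. Hence $wa^{18}w$ is the monodromy factorization of $\pi$ for a suitable system of paths.

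The base is then a union of two disks $D_\pm$, each with three critical values, and a middle annulus. The annulus contains parallel circles $c_0,\dots,c_{18}$ and critical values $p_1,\dots,p_{18}$, with $p_j$ between $c_{j-1}$ and $c_j$. Every $p_j$ has vanishing cycle $\alpha$, and the monodromy along $c_j$ is $a^{j-9}$. Let $b_j$ be a small circle around $p_j$.

Over the regular part of the middle annulus, $a$ is a well-defined fiberwise automorphism. The circle subgroup $T_\alpha$ in the direction of $\alpha$ acts by translations over the whole middle annulus, including the nodal fibers \cite[\S4.2]{FL}.

Choose disjoint collars of the circles $c_j$ and $b_j$. Over a collar with monodromy $a^\kappa$ the fibration is
\[
\RR\times[0,1]\times T^2\quad\text{modulo}\quad(\theta,\rho,x)\sim(\theta+1,\rho,a^\kappa x).
\]
Fix a smooth function $\varphi$ on $[0,1]$ that equals $0$ near $0$ and $1$ near $1$. For integers $m$ and $n$, the map
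\begin{equation}\label{eq:twist}
(\theta,\rho,x)\longmapsto(\theta+n\varphi(\rho),\,\rho,\,a^mx)
\end{equation}
is fiberwise $a^m$ at one end of the collar and fiberwise $a^{m-\kappa n}$ at the other.

Let $n_0,\dots,n_{18}$ be integers with $\sum_j(j-9)n_j=0$. They determine a diffeomorphism of $M$ as follows. It is the identity over $D_\pm$ and near the nodal fibers. It is a fiberwise power of $a$ over each of the $18$ remaining pairs of pants. Over the collars it is given by \eqref{eq:twist}, with $n=n_j$ for $c_j$. For $b_j$ we have $\kappa=\pm1$, so exactly one value of $n$ returns the exponent of $a$ to zero. These diffeomorphisms form a group $\mathcal D\cong\ZZ^{18}$ that normalizes the group of fiberwise translations.

\begin{lemma}\label{lem:nilp}
There is a $\mathcal D$-invariant group $\mathcal P$ of fiberwise translations that maps onto $\MW(\pi)$ and for which $\mathcal P\rtimes\mathcal D$ is nilpotent.
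\end{lemma}

\begin{proof}
Over a collar, a section lifts to a function $\sigma:\RR\times[0,1]\to\RR^2$ with
\[
\sigma(\theta+1,\rho)=a^\kappa\sigma(\theta,\rho)+v
\]
for some $v\in\ZZ^2$. Let $\mathcal P$ consist of the sections for which these lifts are polynomials of degree at most $2$ in $\theta$, over every collar. The unipotent affine map $x\mapsto a^\kappa x+v$ lies in a one-parameter group whose orbits are such polynomials. So linear interpolation deforms every section into $\mathcal P$.

Over a collar, an element of $\mathcal D$ acts by $\sigma(\theta,\rho)\mapsto a^m\sigma(\theta-n\varphi(\rho),\rho)$. For each $\rho$ these are commuting unipotent operators on a vector space of dimension $6$. Elsewhere $\mathcal D$ acts by powers of $a$ or trivially. Hence any product of six operators $g-1$, with $g\in\mathcal D$, annihilates $\mathcal P$.
\end{proof}

\subsection{The action on homology}

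\begin{lemma}\label{lem:hom}
There is a nonzero isotropic vector $v\in e^\perp/\ZZ e$ such that $\mathcal D$ acts on $e^\perp/\ZZ e$ as a finite index subgroup of the unipotent radical of the line $\QQ v$.
\end{lemma}

\begin{proof}
\emph{Step 1: The action is faithful.}
Let $\tau$ be the class of the torus swept out by $\alpha$ along $c_j$; it does not depend on $j$. Take a curve dual to $\alpha$ in a fiber over $c_9$. A nonzero multiple of it bounds a sum of thimbles on each side of $c_9$. The resulting cycle pairs to zero with $e$ but not with $\tau$. So $\tau\ne0$ in $e^\perp/\ZZ e$.

For $1\le j\le17$, the thimbles at $p_j$ and $p_{j+1}$ form a sphere $C_j$ over an arc that crosses $c_j$ once. An element $g\in\mathcal D$ sends $C_j$ to $C_j\pm n_j\tau$. A multiple $\mu\alpha$, with $\mu\ne0$, bounds a sum of thimbles over $D_-$. Together with $\mu$ copies of the thimble at $p_1$, this gives a cycle $C_0$ that $g$ sends to $C_0\pm\mu n_0\tau$. If $g$ acts trivially, then $n_0=\dots=n_{17}=0$, and hence also $n_{18}=0$.
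\smallskip

\emph{Step 2: For $g\in\mathcal D$, the map $g-1$ has rank at most $2$.}
We compute in $\MW(\pi)$. Over the regular part of the middle annulus, a section $\sigma\in\mathcal P$ defines a map $\bar\sigma$ to the circle $T^2/T_\alpha$. Its degree along $b_j$ is zero, because a section over a disk with one nodal fiber is homotopic to zero. So it has the same degree $\lambda(\sigma)$ along every $c_j$.

Suppose that $\lambda(\sigma)=0$. Over each collar, $\bar\sigma$ then lifts to a periodic polynomial in $\theta$, so it is independent of $\theta$. It follows that $g\sigma-\sigma$ takes values in $T_\alpha$ and vanishes over $D_\pm$. The homotopy classes of maps from an annulus to a circle, relative to the boundary, form a cyclic group. Thus $g-1$ maps $\ker\lambda$ into a cyclic subgroup of $\MW(\pi)$, which proves the claim.
\smallskip

\emph{Step 3: Conclusion.}
The action is unipotent by Lemma \ref{lem:nilp}. View the logarithms of its elements as bivectors. By Steps 1 and 2 they span an $18$-dimensional rational space of nilpotent decomposable bivectors. A linear space of decomposable bivectors of dimension greater than $3$ has the form $v\wedge W$, and we may take $v$ integral. A nonzero bivector $v\wedge x$ is nilpotent only if the plane $\langle v,x\rangle$ is degenerate.

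If $v\cdot v\ne0$, we could take $W\subset v^\perp$, and $W$ would be an isotropic subspace of dimension $18$. This is impossible in signature $(2,18)$. So $v$ is isotropic and $W\subset v^\perp$. The Lie algebra $v\wedge v^\perp$ of the radical of $\QQ v$ has dimension $18$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rad}]
Suppose that (3) holds. Then $N$ lies in the radical of a flag whose members have dimensions $1$ and $2$. We saw in the proof of Corollary \ref{cor:uni} that this radical is Ricci-flat realizable, which gives (2).

Choose lifts to $\mathcal P$ of a basis of $\MW(\pi)$. Together with $\mathcal D$ they generate a finitely generated nilpotent group that preserves $\pi$. By Lemma \ref{lem:hom}, its image has finite index in the radical of the flag $\langle e\rangle\subset\langle e,v\rangle$. The group $\Gamma$ is transitive on such flags, because each is standard for some splitting $\Lambda\cong U^{\oplus2}\oplus\mathrm{II}_{1,17}$. So we may conjugate by a diffeomorphism and take the preimage of $N$. This gives (1).

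Suppose instead that the flag has a member $I$ of dimension $3$. Choose a root $\delta\in I^\perp$. The transformations $E(x\wedge\delta)$ with $x\in I\cap\Lambda$ lie in $N$, so the orbit of $\delta$ under the real Zariski closure of $N$ is $\delta+I_\RR$. Then (2) fails by Corollary \ref{cor:uni}.

A group as in (1) has a torsion-free subgroup $H$ of finite index, which is a cocompact lattice in its real Mal'cev completion $S$. The group $S$ maps onto the real Zariski closure of $N$. The orbit $\delta+I_\RR$ meets $P^\perp$ transversely in one point, for every $P\in\Gr$. So the bundle $H\backslash(S\times M)$ contradicts Proposition \ref{prop:obs}, and (1) fails too.
\end{proof}

\section{An equivariant Kummer construction}\label{sec:lat}

Put $G=\SL_2(\RR)\times\SL_2(\RR)$. All actions in this section are continuous. We first blow up the singular points of the Kummer orbifold in the real sense, as Katok and Lewis did for tori \cite{KL}. The problem is then to fill in the resulting copies of $\RR\PP^3$ equivariantly.

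\subsection{Filling in a lens space}
The following construction is modeled on the description of torus actions by Orlik and Raymond \cite{OR}.

\begin{lemma}\label{lem:cone}
Let $X$, $X'$ and $X_0$ be solid tori with $G$-actions and with the same boundary $G$-torus $T$. Suppose that the meridian of $X_0$ has intersection number $\pm1$ with each of the other two meridians. Then the action on $X\cup_TX'$ extends to a disk bundle over $S^2$ with that boundary.
\end{lemma}

\begin{proof}
Both $X\cup_TX_0$ and $X_0\cup_TX'$ are $3$-spheres with $G$-actions. The cones on them are $4$-balls with $G$-actions. Glue these balls along $X_0$. The result is a $4$-ball with a $2$-handle attached along an unknot, and its boundary is $X\cup_TX'$.
\end{proof}

\begin{proposition}\label{prop:fill}
Let $\mathbb V$ be one of the two representations $\RR^2\otimes\RR^2$ and $\RR^2\oplus\RR^2$ of $G$. The action on $\PP(\mathbb V)=\RR\PP^3$ extends to a disk bundle $\mathcal W$ over $S^2$ of Euler number $\pm2$. The elements of $G$ that act on $\mathbb V$ as $\pm1$ act trivially on $\mathcal W$.
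\end{proposition}

\begin{proof}
A disk bundle over $S^2$ with boundary $\RR\PP^3$ has Euler number $\pm2$, so it suffices to construct a disk bundle. The last statement will be clear from the construction.

View $\RR^2\otimes\RR^2$ as the space of real $2\times2$ matrices, with $G$ acting by $m\mapsto g_1mg_2^t$. Write such a matrix as the map $\zeta\mapsto z\zeta+w\bar\zeta$ of $\mathbb C$; its determinant is $|z|^2-|w|^2$. If $u$ and $v$ are unit vectors with arguments $\theta_1$ and $\theta_2$, then the matrix $uv^t$ has
\begin{equation}\label{eq:zw}
z=\tfrac12e^{i(\theta_1-\theta_2)},\qquad w=\tfrac12e^{i(\theta_1+\theta_2)}.
\end{equation}
We record loops in the $(\theta_1,\theta_2)$-plane in units of $\pi$.
\smallskip

\emph{Case 1: $\mathbb V=\RR^2\otimes\RR^2$.}
The matrices of rank one form a torus $T=\RR\PP^1\times\RR\PP^1$ in $\PP(\mathbb V)$, with $H_1(T)=\ZZ^2$. It bounds the invariant solid tori $\{\det\ge0\}$ and $\{\det\le0\}$. By \eqref{eq:zw}, their meridians are $(1,1)$ and $(1,-1)$. Let $X_0$ be the product of the closed hyperbolic disk with $\RR\PP^1$. Its meridian is $(1,0)$, so Lemma \ref{lem:cone} applies.
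\smallskip

\emph{Case 2: $\mathbb V=\RR^2\oplus\RR^2$.}
For $t\in[0,1]$, define an action of $\SL_2(\RR)$ on $\RR^2$ by
\[
g*_t(\rho u)=\rho\,|gu|^{t-1}gu,\qquad\rho\ge0,\quad|u|=1.
\]
This action commutes with real scalars. Using it on both summands gives an action of $G$ on $\PP(\mathbb V)\times[0,1]$, which is the projective action at $t=1$. So it suffices to fill in the action at $t=0$.

Let $S^1$ be the circle of rays in $\RR^2$ and put $T=(S^1\times S^1)/\pm1$. Then $H_1(T)$ consists of the pairs of integers of equal parity. At $t=0$, the space $\PP(\mathbb V)$ is equivariantly the union of the mapping cylinders of the two projections $T\to\RR\PP^1$. These are solid tori with meridians $(0,2)$ and $(2,0)$.

Let $X_0$ be the space of nonzero matrices with $\det\ge0$, modulo positive scalars. It is a solid torus with boundary $T$, and its meridian is $(1,1)$ by \eqref{eq:zw}. This vector forms a basis of $H_1(T)$ with each of $(0,2)$ and $(2,0)$. So Lemma \ref{lem:cone} applies again.
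\end{proof}

\subsection{The actions}

\begin{proof}[Proof of Theorem \ref{thm:lat}]
The group $\SL_2(\mathcal O)$ preserves the lattice $\mathcal O^2$ in $\mathbb V=\RR^2\oplus\RR^2$. The group $\SO^0(q,\ZZ)$ preserves a lattice in $\mathbb V=\RR^2\otimes\RR^2$, once we identify $q$ over $\RR$ with the determinant. In either case the group acts through the image of $G$. Let $\mathbb T$ be the quotient $4$-torus.

Replace each $2$-torsion point of $\mathbb T$ by its sphere of directions, and divide by $\pm1$. The result is a compact manifold $Y$ with an action of $L$. Its boundary consists of $16$ copies of $\PP(\mathbb V)$, which $L$ permutes by the given projective transformations. Attach a copy of $\mathcal W$ to each. By Proposition \ref{prop:fill}, the action extends to the resulting closed manifold $M'$.

Orient $\mathbb T$ so that the copies of $\mathcal W$ have Euler number $-2$, and choose a compatible complex structure on $\mathbb V$. The Kummer surface of $\mathbb T$ is also obtained from $Y$ by attaching these disk bundles. The two gluings differ by orientation-preserving homeomorphisms of $\RR\PP^3$, and these are isotopic to the identity \cite{Bo}. Hence $M'$ is homeomorphic to $M$.

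The restriction map
\[
H^2(M';\QQ)\to H^2(Y;\QQ)=\wedge^2H^1(\mathbb T;\QQ)
\]
is equivariant and onto. Only $\pm1$ acts trivially on $\wedge^2\mathbb V$, so $L$ acts faithfully on $H^2(M')$.

For the last statement, pass to the subgroup that fixes all $2$-torsion points. Let $\Sigma=X\cup_TX_0$ be the first of the two spheres in Lemma \ref{lem:cone}. Then $M'$ contains $16$ invariant cones on $\Sigma$, all inducing the same orientation on $\Sigma$.

Two cones on $\Sigma$ glued along $X_0$ form $S^2\times D^2$. Its double $S^2\times S^2$ is a union of four invariant cones on $\Sigma$, two of each orientation. Taking connected sums at the vertices of two cones of the same orientation, we get an action on $M'\#(S^2\times S^2)\#M'$ in which the two copies of $M'$ are oriented alike. Iterating gives an action on the connected sum of $d/2$ copies of $M'$ and $d/2-1$ copies of $S^2\times S^2$, still faithful on cohomology. This manifold is simply connected and has an even intersection form of signature $(2d-1,10d-1)$. It is therefore homeomorphic to $M_d$ \cite{Fr}.
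\end{proof}

\begin{question}
Does the unipotent radical of an isotropic plane, which is a Heisenberg group of Hirsch length $37$, virtually lift to $\Diff(M)$? Does any irreducible lattice of higher rank act smoothly on $M$ with infinite image in $\Gamma$? Are (1) and (2) of Theorem \ref{thm:solv} equivalent for all subgroups of $\Gamma$?
\end{question}

\end{document}
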